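\documentclass[12pt,a4paper]{amsart}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\mbC}{\mathbb C}
\newcommand{\mbQ}{\mathbb Q}
\newcommand{\mbR}{\mathbb R}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\mcM}{\mathcal M}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\tX}{\widetilde X}
\newcommand{\<}{\left<}
\renewcommand{\>}{\right>}
\def\d{\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[The Burgers-KdV equation for Lagrangian spheres]{The Burgers-KdV equation and the open Gromov-Witten invariants of Lagrangian spheres in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
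A. Buryak showed that the solution of the open KdV equations depends on the boundary variable through a heat equation with a potential. This is a statement about the open Gromov-Witten theory of a point. We prove that the same equation governs, in all genera, the count of holomorphic curves in a symplectic four-manifold with boundary on a Lagrangian sphere that meets another Lagrangian sphere once. As a consequence, we obtain a closed formula for the open invariants of every Lagrangian sphere in a rational surface, with any number of boundary and interior point constraints, in terms of the closed Gromov-Witten invariants of blow-ups.
\end{abstract}

\maketitle

\section{Introduction}

The intersection numbers on the moduli space of stable curves are the Gromov-Witten invariants of a point. By a conjecture of E.~Witten (\cite{Wit91}), proved by M.~Kontsevich (\cite{Kon92}), they are governed by the KdV hierarchy.

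In \cite{PST14} R.~Pandharipande, J.~Solomon and R.~Tessler proposed an analog of this conjecture for surfaces with boundary. A.~Buryak (\cite{Bur15}) proved that its KdV and Virasoro forms are equivalent. His main tool was a new system, the Burgers-KdV hierarchy. The conjecture itself was proved in \cite{BT17,Tes23}.

The theory of a point is a model for the count of curves in a symplectic manifold $X$ with boundary on a Lagrangian submanifold $L$. One expects that these counts also satisfy differential equations that determine them, in all genera, from the closed theory of $X$. Formal candidates for the generating series were proposed in \cite{BB19,ABB23}, and the case $X=\CP^1$ was studied in \cite{BNPT22}. In this paper we find and solve such an equation for actual counts of curves, when $X$ has real dimension four and $L$ is a sphere. We treat point constraints only. Descendants and non-orientable Lagrangians are not considered.

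\subsection{The Burgers-KdV equation}

Let $\tau$ be the Witten-Kontsevich tau-function and let $\Psi$ be the exponential of the open potential of a point. Put $x=t_0$ and set the genus parameter to $1$. By \cite[Theorem 1.1]{Bur15}, the dependence on the variable $s$, which counts boundary marked points, is given by
\begin{gather}\label{eq:burgers}
\frac{\d\Psi}{\d s}=\left(\frac12\d_x^2+w\right)\Psi,\qquad w=\d_x^2\log\tau.
\end{gather}
This is the simplest equation of the Burgers-KdV hierarchy. It leads to the formula of \cite{Bur16} for $\Psi$ in terms of the wave function of the KdV hierarchy.

\subsection{Open invariants in dimension four}

In dimension four, discs through boundary and interior points are counted by Welschinger's invariants (\cite{Wel05,Cho08,Sol06,KS25}), which can be computed by the open WDVV equations (\cite{HS12,Che22}). In positive genus the naive count depends on the points (\cite{IKS03}). Invariant counts are known when the real locus has several components (\cite{Shu15}) and near the tropical limit (see \cite{SS26}). These do not cover our situation, so we start with a definition.

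Let $(X,\omega)$ be a closed connected symplectic four-manifold and $L\subset X$ an oriented Lagrangian sphere. Choose a compatible almost complex structure $J$ and distinct points $p_1,\ldots,p_r\in L$ and $p'_1,\ldots,p'_l\in X\setminus L$. An \emph{odd curve} is a $J$-holomorphic map $u\colon(\Sigma,\d\Sigma)\to(X,L)$ with the following properties.
\begin{itemize}
\item The surface $\Sigma$ is compact, possibly disconnected or empty. Each of its components has boundary and is not contracted by $u$.
\item There is an interior marked point mapped to each $p'_j$, and a boundary marked point mapped to $p_i$ for each $i$ in a subset $I\subset\{1,\ldots,r\}$. The other $p_i$ are called \emph{omitted}.
\item Each boundary circle carries an odd number of marked points.
\end{itemize}
Let $k:=|I|$ and let $h$ be the number of boundary circles. The index of $u$ is $\mu(u)-\chi(\Sigma)-k-2l$, where $\mu$ is the Maslov index. A regular odd curve of index zero has a canonical sign, see Section~\ref{subsection:orientations}.

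A \emph{winding function} for $u$ is a locally constant function $\iota\colon L\setminus u(\d\Sigma)\to\Z$ such that $u_*[\Sigma]+\iota\cdot[L]$ is a cycle. It exists and is unique up to a constant. For $\beta\in H_2(X;\Z)$ let
\begin{gather}\label{eq:definition}
W_\beta(r,l):=\sum_{(u,\iota)}\sgn(u)\,\varpi(h,k)\prod_{i\notin I}\frac{\iota(p_i)^2}{2},\qquad \varpi(h,k):=(-1)^k(-2)^{\frac{h-k}{2}}.
\end{gather}
The sum is over odd curves of index zero and winding functions for which the cycle has class~$\beta$. Thus, we count curves of Euler characteristic $2c_1(\beta)-r-2l$ through all the points, and we correct the count by curves of larger Euler characteristic through fewer points.

\begin{proposition}\label{proposition:invariance}
Suppose that the data are generic and that $J$ is stretched around $L$ in the sense of Section~\ref{subsection:positive}. Then $W_\beta(r,l)$ does not depend on $J$ and on the points, and it does not change under deformations of the pair $(\omega,L)$. If $X$ is monotone, no stretching is needed.
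\end{proposition}

Denote by $\GW_\beta(l)$ the connected Gromov-Witten invariant of $X$ of class $\beta$ and genus $l+1-c_1(\beta)$ with $l$ point insertions. Let
$$
Z^o:=\sum_{\beta,r,l}W_\beta(r,l)\,q^\beta\frac{s^r}{r!}\frac{t^l}{l!},\qquad F^c:=\sum_{\beta\ne0,\,l}\GW_\beta(l)\,q^\beta\frac{t^l}{l!}.
$$
Both series contain all genera. By Gromov compactness and the dimension constraint, all products and specializations of them that we use have finite coefficients.

\subsection{Blow-up series}

Let $Y$ be a closed symplectic four-manifold and let $Y_n$ be its small blow-up at $n$ points, with exceptional classes $E_1,\ldots,E_n$. For $\beta=B-\sum m_iE_i$, where $B\in H_2(Y;\Z)$, we write $q^\beta=q^Be^{\sum m_ix_i}$. Let $F^c_n$ be the series $F^c$ of $Y_n$. Introduce variables $a_1,a_2,\ldots$ and put
$$
T(x):=1+\sum_{m\ge1}a_me^{mx},\qquad \tau(x):=\exp(e^{-x})\,T(x).
$$
By Lemma~\ref{lemma:blowup} below, there is a unique linear map $\<\,\cdot\,\>$ from $\mbQ[a_1,a_2,\ldots]$ to the series in $q^B$ and $t$ such that, for all $n$,
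\begin{gather}\label{eq:bracket}
\<T(x_1)\cdots T(x_n)\>=\exp\left(F^c_n-\sum_{i=1}^ne^{-x_i}\right).
\end{gather}
In other words, $\<a_{m_1}\cdots a_{m_n}\>$ is the virtual count of possibly disconnected closed curves in $Y$ with fixed points of multiplicities $m_1,\ldots,m_n$.

If $E_1$ and $E_2$ have equal areas, then $Y_2$ contains a \emph{standard} Lagrangian sphere of class $E_1-E_2$. We recall its construction in Section~\ref{subsection:standard}.

\subsection{Main results}

For a class $S$ define the operator $\d_S$ by $\d_Sq^\beta:=(\beta\cdot S)q^\beta$.

\begin{theorem}\label{theorem:heat}
Let $S\subset X$ be a Lagrangian sphere that meets $L$ transversally at exactly one point. Then, after the specialization $q^S=1$, we have
\begin{gather}\label{eq:heat}
\frac{\d Z^o}{\d s}=\frac12\d_S^2Z^o+\frac12\left(\d_S^2F^c\right)Z^o.
\end{gather}
\end{theorem}

Let $\Psi$ be the solution of the Burgers-KdV equation~\eqref{eq:burgers} for the blow-up series $\tau(x)$, with the delta function as the initial condition:
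$$
\Psi:=\exp\left(s\left(\frac12\d_{x_1}^2+w(x_1)\right)\right)\sum_{j\in\Z}e^{j(x_1-x_2)},\qquad w(x)=e^{-x}+\d_x^2\log T(x).
$$
This series is universal. Its coefficients are explicit polynomials in the variables $a_m$.

\begin{theorem}\label{theorem:main}
1. For any $Y$, the open invariants of the standard sphere in $Y_2$ are given by
\begin{gather}\label{eq:main}
Z^o=\frac{\<T(x_1)T(x_2)\Psi\>}{\<T(x_1)T(x_2)\>}.
\end{gather}
2. Every Lagrangian sphere in a symplectic rational surface has, after small blow-ups away from it, the same invariants as a standard sphere. Hence, formula~\eqref{eq:main} computes all its invariants $W_\beta(r,l)$.
\end{theorem}

The closed invariants of all blow-ups of the plane can be computed in all genera (\cite{Par14}), so for rational surfaces the formula is effective.

\subsection{Real curves on the ellipsoid}

If $X$ is a quadric and $L$ is a real ellipsoid, then~\eqref{eq:definition} is a weighted count of real algebraic curves. Theorem~\ref{theorem:main} with $Y=\CP^2$ expresses this count, in every genus, through virtual counts of complex plane curves with multiple points. In genus zero we obtain Welschinger's invariants. In degree one we recover the theorem of D.~T.~Lee and F.~Ardila on circles through triples of points (\cite{Lee82,Ard04}).

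\subsection{Related ideas}

The parity condition on boundary circles and the powers of $2$ in~\eqref{eq:definition} are borrowed from the theory of a point (\cite{PST14,Tes23}). Corrections by linking numbers are familiar in dimension six (\cite{Wel13,ES19}), and winding numbers correct a different real count in \cite{LP13}. The degeneration that we use underlies the Abramovich-Bertram formula (\cite{AB01,Vak00}) and its real versions (\cite{Wel07,BP15}). The series $T(x)$ is modelled on the blow-up series of Donaldson theory (\cite{FS96}).

\subsection{Organization of the paper}

In Section~\ref{section:curves} we collect the facts about holomorphic curves that we need. In Section~\ref{section:invariants} we define the signs and prove Proposition~\ref{proposition:invariance}. Sections~\ref{section:heat} and~\ref{section:main} contain the proofs of Theorems~\ref{theorem:heat} and~\ref{theorem:main}. In Appendix~\ref{section:ellipsoid} we discuss the ellipsoid and compare our formula with known numbers.

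\section{Holomorphic curves with boundary}\label{section:curves}

We use the standard compactness and gluing theorems for bordered stable maps (\cite{Liu02,FOOO09}) and for neck stretching (\cite{BEHWZ03,LR01,IP04}, and \cite{BP15} for the real version). Gluing is applied only to configurations that are cut out transversally.

Throughout the paper we fix bounds on the area and on the topological type that are large enough for the invariants in question. All statements refer to curves within these bounds.

\subsection{Generic structures}

We always assume that $J$ is reversed by an anti-symplectic involution $c$ of a neighbourhood of $L$ with fixed locus $L$. The pairs $(J,c)$ form a connected space. A holomorphic map extends across its boundary by reflection in $c$.

By a \emph{curve} we mean a holomorphic map $u\colon(\Sigma,\d\Sigma)\to(X,L)$ with smooth compact domain that contracts no component. It is \emph{open} if every component has boundary, and \emph{simple} if it is injective on an open dense set. Let
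$$
d(u):=\mu(u)-\chi(\Sigma)
$$
be its virtual dimension. By the Riemann-Hurwitz formula, an $m$-fold cover of $u$ has virtual dimension at least $m\,d(u)$, with equality only for unbranched covers.

\begin{lemma}\label{lemma:generic}
For generic data $(J,p,p')$, respectively along a generic path of data, the following holds.\\
1. Every connected curve is a branched cover of a simple curve.\\
2. If a simple curve $u$ passes through $k$ of the points $p_i$ and $l$ of the points $p'_j$, then $d(u)-k-2l$ is at least $0$, respectively $-1$. In the case of equality, $u$ is cut out transversally, its boundary is immersed with only transverse double points, and each of the $k$ points has a single preimage, which lies on the boundary.\\
3. For generic $J$, all unbranched covers of closed simple curves are regular.\\
It is enough to perturb $J$ in an open set that meets all connected curves.
\end{lemma}
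\begin{proof}
Part 2 is the usual transversality theorem for simple curves (\cite{MS12}), applied also to conditions on jets as in \cite[Section 6]{CM07}. Part 3 is \cite[Theorem B]{Wen23}.

For part 1, consider the Riemann surface whose points are the irreducible germs of $J$-curves in $X$. The $c$-invariant germs at points of $L$ form a closed real curve $\Gamma$ in it. A connected curve $u$ lifts to this surface, with boundary in $\Gamma$. The number of preimages of a point is locally constant off $\Gamma$. So the image of the lift, cut along $\Gamma$, is a simple curve with finitely many components. If both sides of a circle of $\Gamma$ were covered, two boundary circles of this simple curve would be tangent to infinite order. Tangency of order $m$ has codimension $m$, so this does not happen. Hence, $u$ is a branched cover of a single component.
\end{proof}

\subsection{Reduction of a stable map}\label{subsection:reduction}

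Let $u$ be a stable map such that no connected component is contracted and the marked points have distinct images. We compute $d(u)$ using the smoothing of the domain. Let $u'$ be the normalization of the non-constant part of $u$, and let $\bar u$ be the union of the distinct simple curves covered by $u'$.

A \emph{joint} is either a node between non-constant branches or a maximal connected contracted subcurve. Its smoothing is a compact surface $G$ attached to $u'$ at $a$ boundary and $b$ interior points. For an interior node $G$ is a sphere. For a boundary node or a collapsed boundary circle $G$ is a disc. Counting Euler characteristics, we get
\begin{gather}\label{eq:reduction}
d(u)=d(\bar u)+e+\nu,\qquad e:=d(u')-d(\bar u),\qquad\nu:=\sum_{\text{joints}}\left(a+2b-\chi(G)\right).
\end{gather}
A joint carries at most one marked point. So, by stability, it contributes at least $1$ to $\nu$.

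\subsection{Positive structures}\label{subsection:positive}

We call $J$ \emph{positive} if $d(u)\ge0$ for all connected closed curves and $d(u)\ge1$ for all connected open curves. This is an open condition, by Gromov compactness and the formula $d(u)=d(u')+\nu$. If $X$ is monotone, then $\mu(u)\ge2$ and every $J$ is positive. For a positive $J$ we have $e\ge0$ in~\eqref{eq:reduction}, and $e\ge1$ if an open component of $\bar u$ is covered more than once.

\begin{lemma}\label{lemma:positive}
Let $M\subset X$ be a Liouville domain with $L\subset M$ and $c_1(M)=0$. Suppose that $\d M=S^3/\Z_n$, $\Z_n\subset SU(2)$, with the contact form of an irrational ellipsoid. Consider a structure, or a path of structures, that is cylindrical near $\d M$ and generic outside $M$. Then it becomes positive after the insertion of a long enough neck along $\d M$. The length can be chosen uniformly when the structure inside $M$ varies in a compact family or is stretched along another hypersurface.
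\end{lemma}
\begin{proof}
Suppose that there are connected curves $u$ that violate positivity for arbitrarily long necks, and pass to a limit. By exactness, the limit has non-constant components $v$ outside $M$. They have negative punctures and no boundary. Let $\chi(v)$ be the Euler characteristic of the domain with the punctures filled in. Trivialize the canonical bundle on $M$ and use this to define $c_1(v)$. Since $L$ is simply connected, $\mu(u)=2\sum c_1(v)$.

If $\theta$ is the ratio of the axes of the ellipsoid, the Conley-Zehnder indices of the Reeb orbits are $2\lfloor j(1+\theta^{\pm1})/n\rfloor+1$, $j\ge1$. In particular, they are positive. For a simple $v$, genericity gives
$$
2c_1(v)-\chi(v)\ge2c_1(v)-\chi(v)-\sum_{\text{punctures}}(\mathrm{CZ}-1)\ge-1.
$$
The left-hand side is even, so it is non-negative. The same then holds for covers.

The domain $\Sigma$ of $u$ is obtained from the filled domains of the curves $v$ by removing discs and attaching other surfaces. A connected surface attached along $b\ge1$ circles has Euler characteristic at most $b$, and less than $b$ if it contains a circle of $\d\Sigma$. Therefore, $d(u)\ge\sum(2c_1(v)-\chi(v))\ge0$, and the first inequality is strict if $u$ is open. This is a contradiction.
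\end{proof}

Apply the lemma with $n=2$ to a neighbourhood of $L$ in $T^*L$. We say that $J$ is \emph{stretched around $L$} if it is joined to one of the resulting structures by a path of positive structures. By the uniqueness of Weinstein neighbourhoods and by the lemma for paths, any two stretched structures are joined by a path of positive ones. The same holds along a deformation of $(\omega,L)$.

\section{Open invariants}\label{section:invariants}

\subsection{Orientations}\label{subsection:orientations}

We first orient the moduli space of domains. Degenerate a marked bordered surface $\Sigma$ to a closed surface with $h$ unit discs attached at their centres. On a given disc, let $\theta_1,\ldots,\theta_j$ be the arguments of the marked points in their cyclic order, and let $e^{-\lambda}>0$ be the gluing parameter. Define $o_\Sigma$ as the product of the complex orientation for the closed surface and the forms
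$$
d\lambda\wedge d\theta_1\wedge\ldots\wedge d\theta_j,
$$
one for each circle. Note that $d\lambda\wedge d\theta_1$ is the complex orientation of the complex gluing parameter $e^{-\lambda-i\theta_1}$. So $o_\Sigma$ is compatible with gluing at interior nodes. For odd $j$ the form has even degree and is cyclically invariant. Hence, $o_\Sigma$ is canonical if all circles are odd. If exactly one circle is even, $o_\Sigma$ depends only on the choice of the first point on this circle.

The determinant line of the linearized operator $D_u$ has the orientation $o_u$ defined by the spin structure of $L$ (\cite[Chapter 8]{FOOO09}). It is also compatible with gluing at interior nodes. The orientations $o_\Sigma$ and $o_u$, together with those of $L$ and $X$, define $\sgn(u)$. All factors other than $o_\Sigma$ have even degree, so their order is irrelevant.

We need an explicit description of $o_u$. Regard $\Lambda:=TL$ as a complex line bundle, so that $TX|_L=\Lambda\oplus\overline\Lambda$. The spin structure is a square root of $\Lambda$. Extend the splitting to $u^*TX=V_1\oplus V_2$ in such a way that the square root of $\overline\Lambda$ extends to a square root of $V_2$. Then $D_u$ is homotopic to the $\overline\d$-operator of the line bundle glued from $V_1$ and $\overline V_2$ on the double of $\Sigma$. This operator has a complex orientation $o_\mbC$, and
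\begin{gather}\label{eq:orientation}
o_u=(-1)^{\frac{\chi(\Sigma)-h}{2}}o_\mbC.
\end{gather}
Indeed, pinch off $h$ discs on which the bundles are trivialized by the spin structure. On the discs the two orientations agree. On the closed part $o_\mbC$ conjugates the summand $V_2$. Together with the $h$ matching conditions, this summand has complex index $\deg V_2+(\chi(\Sigma)-h)/2$, and $\deg V_2$ is even.

\begin{lemma}\label{lemma:signs}
Let a surface $\Sigma_\epsilon$ with odd circles be obtained by smoothing a boundary node with parameter $\epsilon>0$. Let $\Sigma'$ be the normalization, with the preimages $z,z'$ of the node marked. Take $z$ as the first point of its circle, and also $z'$ if it lies on another circle. Then\\
1. $o_{\Sigma_\epsilon}=d\epsilon\wedge o_{\Sigma'}$.\\
2. The gluing preserves $o_u$ if $z$ and $z'$ lie on different circles, and reverses it otherwise.
\end{lemma}
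\begin{proof}
On the double, the gluing is complex linear, so it preserves $o_\mbC$. It lowers $\chi$ by $1$. It lowers $h$ by $1$ in the first case and raises $h$ by $1$ in the second. So part 2 follows from~\eqref{eq:orientation}.

For part 1, pinching interior circles reduces the statement to two models.

Suppose that $z,z'$ lie on different circles. Then $\Sigma_\epsilon$ is the unit disc with interior points $0$ and $e^{-\lambda}$, and $\epsilon=\lambda$. Its orientation is $d\epsilon\wedge d\theta_1\wedge\ldots\wedge d\theta_j$. In the limit, the angles increase monotonically with the angles measured from $z$ and $z'$ on the two discs, which define $o_{\Sigma'}$. One of the two groups of angles has even size, so the order of the groups is irrelevant.

Suppose that $z,z'$ lie on the same circle. We may forget interior points and pairs of consecutive boundary points. Then $\Sigma_\epsilon$ is the annulus $(\mbR\times[0,\pi])/\epsilon^{-1}\Z$ with marked points $0$ and $\xi+i\pi$. It is oriented by the complex gluing parameter $\exp(2\pi i\epsilon(\xi+i\pi))$, that is, by $d\epsilon\wedge(-d\xi)$. The form $-d\xi$ moves the last of the four points of $\Sigma'$ in the positive direction. It remains to note that a disc with three boundary points is a positive point. Indeed, the configuration $(\infty,x,x';i)$ in the upper half-plane is equivalent to $(\infty,0,1;\frac{i-x}{x'-x})$, and the map $(x,x')\mapsto\frac{i-x}{x'-x}$ preserves the orientation for $x<x'$.
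\end{proof}

\subsection{Proof of Proposition~\ref{proposition:invariance}}

Consider a generic path of positive data with parameter $\rho\in[0,1]$. Let $\mcM$ be the one-dimensional space of odd curves of index zero along this path. We orient it by $d\rho$ followed by the orientations above. For a limit $u$ of such curves, \eqref{eq:reduction} and Lemma~\ref{lemma:generic} give $e+\nu\le1$. For $\rho=0,1$ they give $e=\nu=0$, so the sum~\eqref{eq:definition} is finite. If $e+\nu=1$, then $\bar u$ realizes the equality in Lemma~\ref{lemma:generic}.

\subsubsection{Multiple covers}

Suppose that $e=1$. Then the domain of $u$ is smooth and the boundary misses the omitted points. There are finitely many such maps. They have no automorphisms, because each component has a boundary marked point. Near such a map, $\mcM$ is the zero set of an oriented Fredholm section over a Banach manifold without boundary, and the weight in~\eqref{eq:definition} is constant. After a small local perturbation of the section, we can treat these maps as ordinary points of $\mcM$.

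\subsubsection{Nodal curves}

Suppose that $\nu=1$. Then $u'=\bar u$ and there is a single joint, with $(\chi(G),a,b)$ equal to $(1,2,0)$, $(1,0,1)$ or $(0,1,0)$. In the last two cases $G$ contains a whole boundary circle, and hence a marked point. Each point $p_i$ on $\bar u$ has a single preimage, which lies on the boundary. So the second case is impossible. For the same reason, in the first case the joint has no marked point and is just a boundary node.

In the third case an annulus is contracted to some $p_i$, where $\bar u$ is immersed. Near $p_i$, double the approximating curves by $c$. We get surfaces of genus one that converge to an embedded disc with a contracted torus. Foliate a neighbourhood of $p_i$ by holomorphic discs transverse to the embedded one. By positivity of intersections, each leaf meets the approximating surface exactly once. So this surface is a graph over a disc, which is a contradiction.

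Thus, the ends of $\mcM$ over $(0,1)$ come from simple marked open curves $C$ of index $-1$. By the gluing theorem, there is one end for each double point of the boundary of $C$ whose smoothing is odd. Besides, the weight jumps along $\mcM$ when the boundary crosses an omitted point. Marking this point, we again get a simple curve $C$ of index $-1$. In both situations $C$ has exactly one circle $\gamma$ with an even number of marked points. We fix $C$ and a winding function $\iota$, and show that their total contribution to the change of~\eqref{eq:definition} is zero.

\subsubsection{Cancellation}

Let $z_1,\ldots,z_{2m}$ be the marked points on $\gamma$ in their cyclic order. Let $\iota_j$ be the mean of the two values of $\iota$ near the image of $z_j$, and put $\Theta:=\sum(-1)^j\iota_j$. For $z\in\gamma$ between $z_j$ and $z_{j+1}$ let $\alpha(z):=(-1)^j$. If $m=0$, let $\alpha:=1$. For a double point with preimages $z,z'$, let $\kappa(z,z')$ be the sign of the basis of $TL$ formed by the velocities of the boundary at $z$ and at $z'$.

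The smoothing of a double point is odd in two cases:
\begin{enumerate}
\item $z\in\gamma$ and $z'\notin\gamma$;
\item $z,z'\in\gamma$ and $\alpha(z)=-\alpha(z')$.
\end{enumerate}
Let $K_1$ and $K_2$ be the sums of $\alpha(z)\kappa(z,z')$ over the double points of these two types. The function $\iota$ is larger by $1$ on the right of the boundary than on the left. So, as we go along $\gamma$, its mean value increases by $\kappa(z,z')$ at each double point. The two passages through a double point with $\alpha(z)=\alpha(z')$ cancel. Hence,
\begin{gather}\label{eq:winding}
K_1+2K_2=\sum_j(-1)^j(\iota_{j+1}-\iota_j)=-2\Theta.
\end{gather}

Let $\eta$ be the sign of $C$ in its zero-dimensional parametrized moduli space, with $z_1$ taken as the first point. Let $\Sigma$ be the domain of $C$. Reordering the forms, we get in both cases
$$
o_{\Sigma'}=-\alpha(z)\,o_\Sigma\wedge d\theta_z\wedge d\theta_{z'}.
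$$
The matching condition at the node replaces $d\theta_z\wedge d\theta_{z'}$ by $-\kappa(z,z')$. Moving $d\epsilon$ in front of $d\rho$ gives one more sign. So, by Lemma~\ref{lemma:signs}, the end of $\mcM$ is oriented by $-\eta\alpha\kappa\,d\epsilon$ in case (1) and by $\eta\alpha\kappa\,d\epsilon$ in case (2). An end oriented by $\pm d\epsilon$ contributes $\pm$ its weight to the difference of the counts at $\rho=1$ and at $\rho=0$.

Now forget the point $z_j$. The orientation $o_\Sigma$ equals $(-1)^j$ times the orientation for the resulting odd curve, followed by $d\theta_j$. So, as we move along $\mcM$, the omitted point passes from the right of the boundary to the left if $(-1)^j\eta=1$, and in the opposite direction otherwise. Its factor $\iota^2/2$ jumps by $-(-1)^j\eta\,\iota_j$.

Let $h$ and $k$ refer to $C$. Up to the common factors of the other omitted points, the total contribution is
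$$
\eta\left(-\varpi(h-1,k)K_1+\varpi(h+1,k)K_2-\varpi(h,k-1)\Theta\right)=-\eta\,\varpi(h-1,k)\left(K_1+2K_2+2\Theta\right).
$$
It vanishes by~\eqref{eq:winding}. Together with Section~\ref{subsection:positive}, this proves the proposition.

\subsection{Closed curves and blow-ups}

For generic $J$, a connected closed stable map of index zero has $e=\nu=0$. So it is an unbranched cover of a simple curve, and it is regular by Lemma~\ref{lemma:generic}. Therefore, $\GW_\beta(l)$ is the sum of $\sgn(u)/|\Aut u|$ over these maps.

\begin{lemma}\label{lemma:blowup}
Let $E$ be the exceptional class of a small blow-up of $X$ at a point outside $L$. If $\beta\cdot E=0$, then the invariants $W_\beta$ and $\GW_\beta$ of the blow-up are equal to those of $X$. If $\beta\cdot E<0$, they vanish, except that $\GW_E(0)=1$.
\end{lemma}
\begin{proof}
Choose $J$ integrable near the point, stretched around $L$ and otherwise generic, and lift it to the blow-up. Among the counted curves only $E$ itself has a component in the exceptional divisor. So the second claim follows from positivity of intersections. For the same reason, the counted curves with $\beta\cdot E=0$ miss the divisor. The curves counted in $X$ miss the point, so the two counts agree.
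\end{proof}

\section{Proof of Theorem~\ref{theorem:heat}}\label{section:heat}

We place one boundary constraint at the point $p_0:=L\cap S$ and stretch the neck around $S$. Orient $S$ so that $L\cdot S=1$.

\subsection{The degeneration}

Let $U$ be a small round disc cotangent bundle of $S$ such that $L_0:=L\cap U$ is the fibre over $p_0$. We put all the other constraints outside $U$. On $U$, let $c$ be the composition of the fibrewise multiplication by $-1$ with the rotation by $\pi$ about $p_0$. We take $J$ on $U$ to be $O(3)$-invariant, reversed by $c$ and cylindrical near $\d U$, as in \cite{Hin04}.

The union $L\cup S$ is the skeleton of the Milnor fibre of the singularity $\mbC^2/\Z_3$. So it has a neighbourhood $M\supset U$ as in Lemma~\ref{lemma:positive}, with $n=3$. Take $J$ generic outside $M$, with a fixed long neck along $\d M$. Let $J_R$ be obtained by inserting a neck of length $R$ along $\d U$. By a path supported in $M$ we can join $J_R$ to structures with arbitrarily long necks around $L$. By Lemma~\ref{lemma:positive}, this path consists of positive structures. So we may use $J_R$ to compute $Z^o$.

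The symplectic cut along $\d U$ gives two closed manifolds, $\tX$ and $Q$, with a common sphere $\Delta$. Here $Q$ is the monotone $S^2\times S^2$. If $A,A'$ are its rulings, then $[\Delta]=A+A'$, $A\cdot S=1$ and $A'\cdot S=-1$. The involution $c$ extends to $Q$ and to a neighbourhood of $\Delta$ in $\tX$. Its fixed locus in $Q$ is a sphere $\widehat L$. The disc $L_0$ is a hemisphere of $\widehat L$, and $\d L_0=\widehat L\cap\Delta$. By reflection in $c$, the analysis at a boundary puncture is the $c$-invariant part of the analysis at an interior puncture.

\subsection{Limits of curves}

Let $R\to\infty$. A limit of curves consists of a stable map $C$ to $\tX$ and a lower part, which lies in the neck and in $Q$. The map $C$ meets $\Delta$ at interior punctures, with some orders $m_i$, and at boundary punctures. The boundary of $C$ stays on one side of $\d L_0$, so the orders at the boundary punctures are even. Denote them by $2m'_j$.

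\begin{lemma}\label{lemma:limits}
A limit of odd curves of index zero, or of connected closed curves of index zero, has the following form. The map $C$ has smooth domain and is regular and rigid. Its open part is simple, and all $m_i$ and $m'_j$ are equal to $1$. The levels in the neck are trivial. If $p_0$ is one of the constraints satisfied by the curves, then one puncture is capped by a disc through $p_0$ whose double is a smooth curve of class $A+A'$. All other punctures are capped by spheres of class $A$ or $A'$.
\end{lemma}
\begin{proof}
Let $u$ be one of the curves. Let $v$ run over the connected components of the lower part. Denote by $n_v$ the number of punctures that join $v$ to $C$. By exactness, $n_v\ge1$. Let $k_v\le1$ be the number of marked points on $v$, and let $\chi(v)$ be the Euler characteristic of its smoothing with the punctures filled in.

Since $c_1(Q)$ is dual to $2\Delta$, we have $\mu(u)=\mu(C)$. Let $d'(C)$ be $d(C)$ minus the number of boundary punctures. Gluing lowers the Euler characteristic by $2$ at an interior puncture and by $1$ at a boundary puncture. Applying Section~\ref{subsection:reduction} to $C$, we can write the index of $u$ as
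\begin{gather}\label{eq:index}
0=\left(d'(\bar C)-k_C-2l\right)+\left(d'(C')-d'(\bar C)\right)+\nu+\sum_v\left(2n_v-\chi(v)-k_v\right),
\end{gather}
where $k_C$ is the number of boundary marked points on $C$.

By exactness, each non-constant component of $C$ leaves $M$, so genericity applies to it as in Lemma~\ref{lemma:generic}. Simple curves with given orders of contact form a manifold of dimension $d'-2\sum(m_i-1)-2\sum(m'_j-1)$. So the first term in~\eqref{eq:index} is non-negative, and $d'\ge0$ on each component of $\bar C$. By the Riemann-Hurwitz formula, the second term is non-negative too. If $v$ is closed, then $\chi(v)\le2$ and $k_v=0$. Otherwise $\chi(v)\le1$. Hence, all terms in~\eqref{eq:index} are non-negative, and so they vanish.

It follows that $C$ has no joints and is an unbranched cover of the rigid curve $\bar C$, and that $m_i=m'_j=1$. Each $v$ has one puncture and is either a sphere or a disc through $p_0$. In particular, there is at most one boundary puncture.

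A multiply covered component of $\bar C$ has $d'=0$, so it meets no constraints. If it were open, then, since $u$ is odd, each of its boundary circles would contain a puncture. Then $C$ would have at least two boundary punctures. So only closed components are multiply covered, and $C$ is regular by part 3 of Lemma~\ref{lemma:generic}.

Each $v$ reaches $Q$. For a disc this holds because it contains $p_0$. For a sphere it holds because a simple Reeb orbit is not contractible in $\d U=\mbR\mathrm{P}^3$. The end of $v$ has the minimal action. By Stokes' theorem, each level in the neck maps with degree one onto the cylinder over one orbit. Generically, the interior punctures of $C$ avoid $\d L_0$, so their levels have no boundary and are trivial cylinders. For a boundary puncture, the only boundary circle of $v$ runs through all levels down to $p_0$, so the levels are trivial strips.

Finally, a curve in $Q$ that meets $\Delta$ once has class $A$ or $A'$, and the double of the disc has class $A+A'$. A reducible $c$-invariant curve of this class has only one real point, which would have to be $p_0$. It would then meet $\Delta$ at two particular points outside $\d L_0$, and generically $C$ avoids them.
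\end{proof}

\subsection{Curves in the quadric}

\begin{lemma}\label{lemma:caps}
Fix the position $x\in\Delta$ of the puncture. Then the caps of Lemma~\ref{lemma:limits} are regular, and we have the following.\\
1. There is one sphere in each of the classes $A$ and $A'$. Both have sign $+1$.\\
2. For generic $x\notin\d L_0$ there is exactly one disc. It has sign $-1$.\\
3. For $x\in\d L_0$, the signs of the curves obtained by gluing the discs to a given $C$ add up to zero.
\end{lemma}
\begin{proof}
Part 1 is due to Gromov. Smooth spheres of class $A+A'$ with three point conditions, two of which may merge into a tangency, are automatically regular. There is exactly one curve of this class through three points (see \cite{MS12}).

The curve through $p_0$, $x$ and $c(x)$ is smooth and, by uniqueness, $c$-invariant. Its real circle contains $p_0$ and misses $\Delta$, so it lies in $L_0$. Exactly one of its halves contains $x$. By Proposition~\ref{proposition:invariance} for $(Q,\widehat L)$ with $r=l=1$, the sign of this half can be computed in the standard complex structure. There $\widehat L=\{(y,\bar y)\}\subset\CP^1\times\CP^1$, oriented by the first factor, and the discs are the maps
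\begin{gather}\label{eq:discs}
\zeta\mapsto\left(f(\zeta),\overline{f(\bar\zeta)}\right),\qquad\operatorname{Im}\zeta\ge0,
\end{gather}
with $f\in PGL_2(\mbC)$. By~\eqref{eq:orientation}, $o_u$ is the complex orientation of $PGL_2(\mbC)$. The evaluation map $f\mapsto(f(\infty),f(i),\overline{f(-i)})$ reverses the orientation. This proves part 2.

In part 3, the sign of the glued curve is the product of the sign of the disc and a factor that depends only on $C$. The sign of the disc is defined by a fixed orientation of the automorphism group of its domain and by three further orientations. These are the spin orientation for the pair $(TQ(-\log\Delta),TL_0(-\log\d L_0))$ and the orientations of $T_{p_0}L_0$ and of $T_x\d L_0$.

The point $x$ corresponds to a great circle of $S$ through $p_0$. The reflection in this circle acts holomorphically on $Q$, fixes $p_0$ and $x$, and acts on $L_0$ as a reflection. So it permutes our discs and reverses all three orientations. Hence, it changes the sign of each disc, and the sum of the signs is zero.
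\end{proof}

\subsection{Summation}

All configurations of Lemma~\ref{lemma:limits} are regular. So, for large $R$, each of them is glued to a unique regular $J_R$-curve. The proof of Lemma~\ref{lemma:limits} applies equally to sequences of stable maps, so there are no other stable maps to consider. In particular, the counts do not change when $J_R$ is perturbed to a generic structure. The signs are multiplicative under gluing at interior punctures.

We write $\equiv$ for equality after the specialization $q^S=1$. Since $H_2(U)=\Z S$, the class of a glued curve modulo $S$ does not depend on the caps. We will use the identity
$$
\sum_{\varepsilon\in\{\pm1\}^n}(y+\varepsilon_1+\ldots+\varepsilon_n)^2=2^n(y^2+n).
$$

Let $C_0$ run over the connected closed rigid curves in $\tX$. Let $n_0$ be the number of punctures of $C_0$, and let $[C_0]$ be its monomial multiplied by $\sgn(C_0)/|\Aut C_0|$. Each cap contributes $\pm1$ to the intersection number with $S$. Therefore,
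\begin{gather}\label{eq:closed}
\d_SF^c\equiv0,\qquad\frac12\d_S^2F^c\equiv\sum_{C_0}n_02^{n_0-1}[C_0].
\end{gather}

Let $C$ run over the rigid odd curves in $\tX$ that have no boundary punctures, together with a winding function. Let $n$ be the number of punctures, and let $[C]$ be the monomial of $C$ multiplied by its weight from~\eqref{eq:definition}. If all caps are spheres, then $\iota$ is constant on $L_0$ and $\beta\cdot S=\iota(p_0)+\varepsilon_1+\ldots+\varepsilon_n$. Computing $Z^o$ with all constraints outside $U$, we get
\begin{gather}\label{eq:open}
Z^o\equiv\sum_C2^n[C],\qquad\frac12\d_S^2Z^o\equiv\sum_C2^{n-1}\left(\iota(p_0)^2+n\right)[C].
\end{gather}

To compute $\d Z^o/\d s$, we add the constraint $p_0$. There are four kinds of terms.
\begin{enumerate}
\item The point $p_0$ is omitted. These terms give $\sum_C2^{n-1}\iota(p_0)^2[C]$.
\item The disc is attached at an interior puncture of an open component. It has sign $-1$, and $\varpi(h+1,k+1)=-\varpi(h,k)$. These terms give $\sum_Cn2^{n-1}[C]$.
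\item The disc is attached to a closed component $C_0$. There are no other closed components, since each component of an odd curve has boundary. With the same signs, these terms give $\sum_{C_0}n_02^{n_0-1}[C_0]\cdot\sum_C2^n[C]$.
\item The disc is attached at a boundary puncture. The numbers $h$ and $k$ and the values of $\iota$ outside $U$ do not depend on the disc. These terms cancel by Lemma~\ref{lemma:caps}.
\end{enumerate}
By~\eqref{eq:open}, the sum of (1) and (2) is $\frac12\d_S^2Z^o$. By~\eqref{eq:closed} and~\eqref{eq:open}, the contribution of (3) is $\frac12(\d_S^2F^c)Z^o$. This proves Theorem~\ref{theorem:heat}.

\section{Proof of Theorem~\ref{theorem:main}}\label{section:main}

The specialization $q^S=1$ loses information. We recover it by applying Theorem~\ref{theorem:heat} to all blow-ups at once.

\subsection{Standard spheres}\label{subsection:standard}

Take a Darboux chart on $Y$ with complex coordinates $(z,y)$. Blow up points $(z_i,0)$, using a K\"ahler form that is invariant under the rotation of $y$. The function $z$ becomes a Lefschetz fibration with one critical point on each $E_i$. At this point the moment map is equal to $\omega(E_i)$. Suppose that $\omega(E_i)=\omega(E_j)$, and join $z_i$ to $z_j$ by an arc that avoids the other points. The part of this level of the moment map that lies over the arc is a Lagrangian sphere $L_{ij}$ of class $E_i-E_j$. The standard sphere is $L:=L_{12}$.

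We regard $Y_n$ as the blow-up of $Y_2$ at $n-2$ points outside $L$. Let $Z^o_n$ be the series $Z^o$ of $(Y_n,L)$. Let $G_n$ be the series~\eqref{eq:bracket}, and put
$$
Z_n:=G_nZ^o_n,\qquad Z'_n:=\<T(x_1)\cdots T(x_n)\Psi\>.
$$
We will prove that $Z_n=Z'_n$ for all $n\ge2$. The case $n=2$ is formula~\eqref{eq:main}.

\subsection{Common properties}

\begin{lemma}\label{lemma:properties}
The series $Z_n$ have the following properties, and so do the series $Z'_n$.\\
1. $Z_n$ is a symmetric power series in $e^{x_3},\ldots,e^{x_n}$, and $Z_{n+1}|_{e^{x_{n+1}}=0}=Z_n$.\\
2. The coefficient of $q^Be^{\sum m_ix_i}$ vanishes if $m_3+\ldots+m_n$ exceeds a constant that depends only on $B$.\\
3. $Z_n|_{s=0}=G_n\sum_{j\in\Z}e^{j(x_1-x_2)}$.\\
4. For $n\ge3$, we have
\begin{gather}\label{eq:hirota}
\left.\left(\frac{\d}{\d s}-\frac12(\d_{x_1}-\d_{x_3})^2-e^{-x_1}\right)Z_n\right|_{x_3=x_1}=0.
\end{gather}
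\end{lemma}
\begin{proof}
Property 1 follows from Lemma~\ref{lemma:blowup} and deformation invariance. Property 3 holds because the only odd curve without boundary marked points is the empty one.

For property 2, we may assume that $m_3,\ldots,m_n$ are positive. Let $m$ be their sum, so that $n-2\le m$. A fixed Darboux ball away from $L$ contains $n-2$ disjoint balls of capacity $c_0/\sqrt{n-2}$, where $c_0>0$ does not depend on $n$. Deform the form so that $E_3,\ldots,E_n$ have this area, and let the areas of $E_1$ and $E_2$ tend to zero. A class with a non-zero coefficient has non-negative area. Therefore, $\omega(B)\ge c_0m/\sqrt{n-2}\ge c_0\sqrt m$. The same argument bounds the weights of the monomials in the $a_m$ that contribute to the coefficient of $q^B$ in $\<\,\cdot\,\>$. This gives property 2 for $Z'_n$.

For property 4, deform the third blow-up so that it lies in the same chart and has the same area as the first two. Choose arcs from $z_1$ to $z_2$ and to $z_3$ that meet only at $z_1$ and have different directions there. Then $S:=L_{13}$ meets $L$ transversally at one point. We have $\d_S=\d_{x_1}-\d_{x_3}$, and the specialization $q^S=1$ means $x_3=x_1$. By~\eqref{eq:closed},
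$$
\d_SG_n\equiv0,\qquad\d_S^2G_n\equiv\left(\d_S^2F^c_n-2e^{-x_1}\right)G_n.
$$
So equation~\eqref{eq:hirota} for $Z_n$ is equation~\eqref{eq:heat} multiplied by $G_n$. For $Z'_n$ it follows from the identity
$$
\left.\frac12(\d_{x_1}-\d_{x_3})^2\big(T(x_1)T(x_3)\Psi\big)\right|_{x_3=x_1}=T(x_1)^2\left(\frac12\d_{x_1}^2+(\log T)''(x_1)\right)\Psi
$$
and from the Burgers-KdV equation for $\Psi$.
\end{proof}

\subsection{Uniqueness}

We prove that $Z_n=Z'_n$ by induction on the power of $s$. Property 3 gives the base. Suppose that the coefficients of $s^r$ agree for all $n$. Fix $B$ and $l$, and let $D(m_1,m_2;m_3,\ldots,m_n)$ be the coefficient of $s^{r+1}t^lq^Be^{\sum m_ix_i}$ in $Z_n-Z'_n$. Equation~\eqref{eq:hirota} for $n+1$ points, together with property 1, gives
$$
D(m_1,m_2;m_3,\ldots,m_n)=-\sum_{j\ge1}D(m_1-j,m_2;j,m_3,\ldots,m_n).
$$
By property 2, we can use downward induction on $m_3+\ldots+m_n$, and we get $D=0$. This proves part 1 of the theorem.

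\subsection{Rational surfaces}

We use three facts about a symplectic rational surface $(X,\omega)$.
\begin{itemize}
\item A class $\xi$ of a smooth sphere with $\xi^2=-2$ and $c_1(\xi)=0$ contains a Lagrangian sphere if and only if $\omega(\xi)=0$ (\cite[Theorem 1.4]{LW12}).
\item If $X$ is a blow-up of the plane, then in a suitable standard basis such a class is, up to sign, $E_1-E_2$ or $H-E_1-E_2-E_3$ (\cite[Proposition 4.10]{LW12}).
\item Homologous Lagrangian spheres are related by a symplectomorphism that acts trivially on homology (\cite[Corollary 1.2]{BLW14}).
\end{itemize}
By Lemma~\ref{lemma:blowup}, small blow-ups away from $L$ lose no invariants, so we may assume that $X$ is a blow-up of the plane. By the second fact, $[L]$ is the difference of two orthogonal exceptional classes. They have equal areas and are represented by disjoint spheres. Let $Y$ be the blow-down. Shrinking the two balls simultaneously, we deform $\omega$ to the form on $Y_2$ through forms that vanish on $[L]$.

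By the first fact, each of these forms has a Lagrangian sphere of class $[L]$. By the third, the invariants do not depend on the choice of this sphere. A Lagrangian sphere persists when the form moves slightly along the path. So, by Proposition~\ref{proposition:invariance}, the invariants are constant along the path. This completes the proof of Theorem~\ref{theorem:main}.

\appendix

\section{Real curves on the ellipsoid}\label{section:ellipsoid}

Let $X=\CP^1\times\CP^1$ and $L=\{(y,\bar y)\}$. For generic points we can use the standard complex structure. Indeed, each component of the double of a stable map of index zero passes through the expected number of generic points. So it is the normalization of a nodal curve, it is regular, and it misses the other points (\cite{Vak00}). Thus,~\eqref{eq:definition} counts halves of real algebraic curves that are divided by their real loci.

The blow-up of $X$ at one point is $Y_2$ for $Y=\CP^2$. The classes that come from $X$ are $dH-m_1E_1-m_2E_2$ with $m_1+m_2=d$. They correspond to real curves of bidegree $(d,d)$.

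\subsection{Circles}

Take $\beta=H-(n+1)E_1+nE_2$ and $l=0$. The coefficient of $q^Ht^0$ in $\<f\>$ is the coefficient of $a_1^2$ in $f$. So we may put $w=e^{-x}+a_1e^x-2a_1^2e^{2x}$. If $\Psi=\sum\Psi_ja_1^j$, then the coefficient of $q^Ht^0$ in~\eqref{eq:main} is $\Psi_2+(e^{x_1}+e^{x_2})\Psi_1$.

Let $\lambda_j:=(n+j)^2/2$ and $g_j:=(\zeta-\lambda_j)^{-1}$. Expanding the resolvent of $\frac12\d_x^2+w$, we get
$$
\sum_r\frac{W_\beta(r,0)}{\zeta^{r+1}}=g_0g_1(g_1g_2+g_0g_1+g_{-1}g_0-2g_2-2g_{-1})+g_0^2(g_1+g_{-1})+g_1^2(g_2+g_0).
$$
Since $\lambda_{j+1}-2\lambda_j+\lambda_{j-1}=1$, the right-hand side is equal to $g_0^2g_1^2$. Therefore,
$$
W_\beta(r,0)=\sum_{a+b=r-3}(a+1)(b+1)\lambda_0^a\lambda_1^b.
$$
On the other hand,~\eqref{eq:definition} is a sum over the oriented circles through three of the $r$ points. Each of them has sign $+1$, and $\varpi(1,3)=\frac12$. So exactly $2(a+1)(b+1)$ of these circles have $a$ points on the left and $b$ points on the right. This is the theorem of \cite{Lee82,Ard04}.

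\subsection{Welschinger invariants}

The number $W_{\beta+jL}(r,l)$ is a polynomial in $j$, so it can be evaluated at the class $\frac d2(A+A')$. Let $Z_0$ be the generating series of these values. Let $\chi^d_r$ be the Welschinger invariant of bidegree $(d,d)$ with $r$ real points.

\begin{proposition}
For $r+2l=4d-1$, the coefficient of $q^d\frac{s^r}{r!}\frac{t^l}{l!}$ in $\log Z_0$ is $\pm2^{\frac{3-r}2-l}\chi^d_r$.
\end{proposition}
\begin{proof}
With this normalization, $\iota$ is the sum of the normalized winding functions of the components. Expand the factors $\iota(p_i)^2$. Each omitted point becomes an edge, possibly a loop, of a graph whose vertices are the components. The series $\log Z_0$ is the sum over connected graphs. For such a graph with $e$ edges we have $r+2l=4d-\chi(\Sigma)+e\ge4d-1$, with equality only for a tree of discs.

Now sum over the $2^l$ ways to replace some of the points $p'_j$ by their conjugates. The conjugate of the disc~\eqref{eq:discs}, for a rational function $f$, is given by $f(-\zeta)$. This operation preserves $o_u$. For a disc with $k'$ boundary and $l'$ interior points it multiplies $o_\Sigma$ by $(-1)^{l'-1+(k'-1)/2}$. This is $1$, because $k'+2l'\equiv3\pmod4$. The winding function changes its sign. So conjugating a leaf cancels all trees with at least one edge.

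What remains is $\varpi(1,r)$ times the signed number of halves of real rational curves. By \cite{Cho08,Sol06}, this number is $\pm2\chi^d_r$.
\end{proof}

For example, the coefficient of $s$ in~\eqref{eq:main} gives
$$
\pm\chi^d_1=2^{2d-3}\sum_{a+b=d}(a-b)^2\,\GW_{aA+bA'}(2d-1).
$$
For $d=2,3,4,5$ we get $0$, $16$, $256$ and $26880$, in agreement with \cite{Wel07}.

\end{document}
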